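# Every non-amenable group has a non-Bernoulli factor of a Bernoulli shift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countable non-amenable group has an essentially free, finite-valued factor of a Bernoulli shift that is not isomorphic to any Bernoulli shift, even after taking a product with an arbitrary action. For free groups this answers a question of Bowen. It follows that the factor theorem of Ornstein and Ornstein–Weiss characterizes amenability. A variant of the construction gives an automorphism-invariant process on the regular tree that has trivial tail but is not a factor of IID. This answers a question recorded by Lyons and by Backhausz, Gerencsér, Harangi and Vizer.

## 1. Introduction

We consider a group $G$ acting on a countable set $V$ with a base point $o$, in one of two cases.

- **(I)** $G$ is a countable non-amenable group, acting on $V=G$ by left multiplication.
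- **(II)** $V$ is the vertex set of the $d$-regular tree $T_d$, $d\ge3$, and $G=\operatorname{Aut}(T_d)$.

A *process* is a random family $(X_v)_{v\in V}$ with values in a standard Borel space. It is *invariant* if its law is $G$-invariant. A *factor* of a process is its image under an equivariant measurable map. An *isomorphism* is a factor map that is invertible modulo null sets. In case (I), IID processes are the Bernoulli shifts over $G$. The *tail* of $X$ is $\bigcap_F\sigma(X_v:v\notin F)$, where $F$ ranges over finite sets.

We settle two basic questions about factors of IID.

**Is every factor of IID isomorphic to an IID process?** Ornstein [17] proved this for $\mathbb Z$. Ornstein and Weiss [19] proved it for essentially free factors over every countably infinite amenable group.

Popa [20], building on Popa–Sasyk [22], found counterexamples for infinite groups with property (T). They are the quotients $K^G/K$ for compact abelian groups $K$. His argument applies more generally to groups whose Bernoulli shifts are cocycle superrigid, such as those in [21]. Austin [2] gave a geometric proof for certain property (T) groups.

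These examples do not help for free groups, where $K^G/K$ is Bernoulli by the Ornstein–Weiss map. The question for free groups was raised by Bowen [7]. It appears again in [9, §7.1.1] and [14, Question 2.1].

**Theorem A.** *In cases (I) and (II) there is a finite-valued factor of IID $\widetilde X$ that is not isomorphic to any IID process. Moreover, $\widetilde X\times W$ is not isomorphic to an IID process for any probability-preserving action $W$ of $G$. In case (I), $\widetilde X$ is essentially free and is a factor of every nontrivial Bernoulli shift over $G$.*

Together with the theorem of Ornstein and Weiss, this gives a characterization.

**Corollary.** *A countably infinite group is amenable if and only if every essentially free factor of its Bernoulli $2$-shift is isomorphic to a Bernoulli shift.*

**Is every invariant process with trivial tail a factor of IID?** On $\mathbb Z$ the answer is no, by the examples of Ornstein [18] and Kalikow [11]; see [14, §2]. On $T_d$ the question is stated as open by Lyons [14, §2] and by Backhausz, Gerencsér, Harangi and Vizer [3].

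**Theorem B.** *In cases (I) and (II) there is a finite-valued invariant process $Y$ with trivial tail that is not a factor of IID. In fact, $\mathbb P(Y_o\ne\widehat Y_o)>1/3$ for every invariant coupling of $Y$ with a factor of IID $\widehat Y$ on the same alphabet.*

The process $Y$ is a weak limit of factors of IID, so correlation bounds such as those of [3, 4] cannot detect it. We do not settle the related question of whether every finitely dependent process on $T_d$ is a factor of IID.

### Idea of the proof

An IID process can be perturbed by a little noise. The perturbation rarely changes a given finite-valued observable, but it destroys almost all occurrences of any sufficiently rare event. We construct processes for which these two properties are incompatible.

The construction is a tower of increasingly sparse random sets. Each vertex at a given level holds a message, split into $N$ random shares. The message of a vertex consists of fingerprints of shares held by its parents at the next level. We show that a perturbation preserving a fixed fraction of the bottom level must preserve almost as large a fraction of every level.

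For Theorem B, a child reads all but one of the shares of each parent. A single child learns nothing about the parent's message, which gives a trivial tail. However, a change in that message is noticed by almost all children.

For Theorem A, a child reads one share of each of many parents. Hidden phases in $\mathbb Z/N$ organize the shares into $N$ sheets, and each child reads from a single sheet. A sampler that knows the phases can put all dependence on higher levels into one sheet. This makes the tower a factor of IID. The output, however, does not reveal which sheet was used. If the output were isomorphic to an IID process, its own noise would treat all sheets alike, and a spectral estimate shows that such noise cannot hide a change from the children.

Several ingredients come from elsewhere. The rigid hierarchy is in the spirit of [18]. Forgetting a global phase, and playing a deformation against a spectral gap, come from [19, 20, 21]. The phases act like the trapdoor of a cryptographic commitment [10]. We also use additive secret sharing, Reed–Solomon fingerprints, distance amplification by expanders as in [1], and cycle counting by the spectral radius as in [6].

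## 2. Tools

In case (I), choose a finite symmetric subset of $G\setminus\{1\}$ that generates a non-amenable subgroup. Give $V$ the corresponding Cayley graph structure, which need not be connected. In both cases $G$ now acts transitively on a regular graph. Write $d$ for its degree, $B(v,r)$ for its balls, and $P$ for its simple random walk operator on $\ell^2(V)$. The operator $P$ is symmetric, and $\|P\|<1$ by Kesten's theorem [13].

For every diagonally invariant $f:V\times V\to[0,\infty]$ we have the *mass transport principle*
$$\sum_v f(o,v)=\sum_v f(v,o).$$
Indeed, $f(1,v)=f(v^{-1},1)$ in case (I), and $f(o,v)=f(v,o)$ in case (II).

We use two further published results.

**Bits generate uniform labels.** In case (I), every nontrivial Bernoulli shift factors onto every Bernoulli shift, including the one with base $[0,1]$ (Bowen [8]). In case (II), IID uniform labels in $[0,1]$ are a factor of IID fair bits (Ball [5]).

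**Gaussian noise.** Let $(\zeta_v,\zeta'_v)_{v\in V}$ be independent pairs of jointly Gaussian standard normal variables with correlation $\theta\in(0,1)$. Nelson's hypercontractive inequality [16] states that, for nonnegative measurable $f,g$,
$$\mathbb E f(\zeta)g(\zeta')\le\|f\|_{1+\theta}\|g\|_{1+\theta}.$$
In particular,
$$\mathbb E f(\zeta)g(\zeta')\le\big(\mathbb Ef(\zeta)\,\mathbb Eg(\zeta')\big)^{1/(1+\theta)}\qquad\text{if }0\le f,g\le1. \tag{1}$$
For every finite-valued measurable $f$, strong continuity of the Ornstein–Uhlenbeck semigroup gives
$$\mathbb P\big(f(\zeta)\ne f(\zeta')\big)\to0\qquad\text{as }\theta\to1. \tag{2}$$

Call a coupling $(X,X')$ *hypercontractive* if there is $\theta\in(0,1)$ such that, for all measurable $E,E'$,
$$\mathbb P(X\in E,\ X'\in E')\le\big(\mathbb P(X\in E)\,\mathbb P(X'\in E')\big)^{1/(1+\theta)}. \tag{3}$$

The next lemma is a version, in a random environment, of the spectral principle used in [3, 4, 12, 15].

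**Lemma 1.** *Let $\mathcal E$ be a random object with $G$-invariant law, and let $\xi$ be an IID process independent of $\mathcal E$. Let $A=(A(v,w))_{v,w\in V}$ be a real matrix of bounded range that is an equivariant function of $\mathcal E$, with $\|A\|_{\ell^2\to\ell^2}\le L$ almost surely. Let $(g_v)$ be a real square-integrable equivariant function of $(\mathcal E,\xi)$ with $\mathbb E[g_v\mid\mathcal E]=0$. Then*
$$\mathbb E(Ag)_o^2\le L^2\,\mathbb Eg_o^2.$$

*Proof.* For finite $F\subset V$, let $\mathcal H_F$ be the closed span in $L^2$ of the products $f(\mathcal E)\prod_{u\in F}f_u(\xi_u)$, where each $f_u(\xi_u)$ has mean zero. These spaces form an orthogonal decomposition of $L^2(\mathcal E,\xi)$. Each is preserved by multiplication by bounded functions of $\mathcal E$.

Write $g_{v,F}$ for the component of $g_v$ in $\mathcal H_F$. Since $g_{v,\varnothing}=0$, mass transport gives
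$$\mathbb Eg_o^2=\sum_u\sum_{F\ni u}\frac{\mathbb Eg_{o,F}^2}{|F|}=\sum_{F\ni o}\frac1{|F|}\,\mathbb E\sum_vg_{v,F}^2.$$
The same identity holds for $Ag$, whose components are $(Ag)_{v,F}=\sum_wA(v,w)g_{w,F}$. For each $F$, we have $\sum_v(Ag)_{v,F}^2\le L^2\sum_vg_{v,F}^2$ almost surely. Summing proves the lemma. ∎

## 3. The two towers

### 3.1 Parameters

For $j\ge1$ put
$$N_j=2^{10^j},\qquad D_j=N_j^6,\qquad \ell_j=N_j^{71},\qquad M_j=N_j^{96}.$$
These will be the number of shares, the mean number of parents, the length of a share, and the mean number of children. Note that $N_{j+1}=N_j^{10}$ and $N_1\cdots N_j\le N_j^{10/9}$. Put
$$\lambda_0=1,\qquad\lambda_j=(N_1\cdots N_j)^{-90},\qquad\kappa_j=\frac{D_j}{\lambda_j}=\frac{M_j}{\lambda_{j-1}}.$$
Then $N_j^{-100}\le\lambda_j\le N_j^{-90}$ and $\kappa_j\le N_j^{106}$.

Choose an integer $a\ge1$ with $\|P\|^a\le2^{-200}$. Put
$$r_j=a10^j,\qquad p_j=P^{r_j},\qquad R_0=0,\qquad R_j=R_{j-1}+2r_j.$$
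Thus $\|p_j\|\le N_j^{-200}$, and in particular $\kappa_jp_j(v,w)\le1$. Since $R_j\le3a10^j$, we have
$$b_j:=|B(o,R_j)|\le N_j^b,\qquad\text{where }b=3a\log_2(d+1).$$

Fix an integer $C\ge2b+300$. Let $\mathbb K_j$ be the field with $Q_j=N_j^{Cj}$ elements. Then
$$Q_j\ge N_j^{300}b_j^2,\qquad Q_{j+1}\le Q_j^{20},\qquad b_jQ_j^{-\gamma}\to0\ \text{ for every }\gamma>0. \tag{4}$$

Let $\mathcal P_j$ be the additive group of polynomials over $\mathbb K_j$ of degree less than $\ell_j$. Let $\mathcal M_{j-1}$ be the family of subsets of
$$\mathbb K_j\times(\mathbb Z/N_j)\times\mathbb K_j\times\mathbb K_j$$
with at most $2D_jN_j$ elements. Its members are the *messages of level $j-1$*. For $j\ge1$,
$$|\mathcal M_j|\le(Q_{j+1}^4)^{2N_{j+1}^7}\le Q_j^{160N_j^{70}}\le Q_j^{\ell_j}=|\mathcal P_j|.$$
We can therefore fix injections $\iota_j:\mathcal M_j\to\mathcal P_j$.

### 3.2 Seeds

The *seeds of layer $j$*, for $j\ge1$, are the following finite-valued random variables. All seeds in all layers are independent.

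1. A set $S_j\subset V$ containing each vertex independently with probability $\lambda_j$.
2. For each ordered pair $(v,w)$ at distance at most $r_j$, a coin $c^j_{vw}\in\{0,1\}$ of mean $\kappa_jp_j(v,w)$.
3. For each $v$, a *name* $x^j_v$ and an *evaluation point* $t^j_v$, both uniform in $\mathbb K_j$.
4. For each $v$, two *phases* $\alpha^j_v,\beta^j_v$, both uniform in $\mathbb Z/N_j$.
5. For each $v$, a *pad* $(\pi^j_{v,k})_{k\in\mathbb Z/N_j}$, uniform among the vectors in $\mathcal P_j^{N_j}$ with sum zero.

Put $S_0=V$. The *environment* $\mathcal E$ consists of items 1–3 for all layers. The remaining seeds form an IID process independent of $\mathcal E$.

The family of all seeds is a factor of IID uniform labels on $V$. Only the coins need comment. Order $B(v,r_j)$ using auxiliary IID uniform labels. If $w$ is the $i$th vertex in this order, use the $i$th of a list of fresh uniform variables at $v$ to toss $c^j_{vw}$.

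Call $w$ a *$j$-parent* of $v$ if $w\in S_j$ and $c^j_{vw}=1$. Every vertex has $D_j$ such parents in expectation.

### 3.3 The recursion

We will define messages $m^j_v\in\mathcal M_j$ for all $j\ge0$ and all $v\in V$. For $j\ge1$, the *shares* of $w$ are the polynomials
$$s^j_{w,k}=\pi^j_{w,k}+\mathbf 1\{k=\alpha^j_w\}\,\iota_j(m^j_w),\qquad k\in\mathbb Z/N_j. \tag{5}$$
They sum to $\iota_j(m^j_w)$, so together they determine the message.

We say that $v$ *reads* $(w,k)$ in layer $j$ if $w$ is a $j$-parent of $v$, the vertex $v$ has at most $2D_j$ such parents, and
$$\begin{cases}k=\alpha^j_w+\beta^j_v&\text{in tower A},\\ k\ne\alpha^j_w+\beta^j_v&\text{in tower B}.\end{cases}$$
The messages are required to satisfy
$$m^{j-1}_v=\big\{\big(x^j_w,\ k,\ t^j_v,\ s^j_{w,k}(t^j_v)\big):\ v\text{ reads }(w,k)\text{ in layer }j\big\}. \tag{6}$$
Thus $m^{j-1}$ is obtained from $m^j$ and the seeds of layer $j$ by an equivariant rule of bounded range.

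The *$n$th truncation* is defined by setting $m^j_v=\varnothing$ for $j\ge n$ and using (6) for $j=n,n-1,\dots,1$.

**Lemma 2 (tower A).** *In tower A, for every $j$ and $v$, the value of $m^j_v$ in the $n$th truncation is almost surely eventually constant. The limits satisfy (6), and $m^j$ is an equivariant function of the seeds of the layers greater than $j$.*

*Proof.* If $\beta^{i+1}_u\ne0$, then every share read by $u$ in layer $i+1$ equals the corresponding pad coordinate. In that case $m^i_u$ does not depend on $m^{i+1}$.

Consequently, the value of $m^j_v$ computed from $m^n$ can depend on $m^n$ only if there is a chain $v=v_j,v_{j+1},\dots,v_{n-1}$ such that

- $v_i$ is an $i$-parent of $v_{i-1}$ for $j<i<n$, and
- $\beta^{i+1}_{v_i}=0$ for $j\le i<n$.

The expected number of these chains is
$$\frac1{N_{j+1}}\prod_{i=j+1}^{n-1}\frac{D_i}{N_{i+1}},$$
which tends to zero. Almost surely there is an $n$ with no chain, and then all truncations from the $n$th onward agree at $(j,v)$. The remaining assertions pass to the limit from the truncations. ∎

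This defines tower A.

To define tower B, take a subsequential weak limit of the joint laws of seeds and messages in its truncations. Such a limit exists because these laws live on a countable product of finite sets. The limit is invariant, the seeds have the prescribed law, and (6) holds almost surely. Moreover,
$$m^j\text{ is independent of the seeds of layers }1,\dots,j. \tag{7}$$
Each instance of these properties is a closed condition that holds in all sufficiently high truncations.

### 3.4 The visible process

In either tower put $Y_v=m^0_v$. The process $Y$ is finite-valued. Define
$$X_v=(Y_v,X_v^1,X_v^2,\dots),\qquad X^j_v=\begin{cases}\big(x^j_v,(s^j_{v,k})_k\big)&\text{if }v\in S_j,\\ *&\text{otherwise.}\end{cases}$$
Since $\sum_j\lambda_j<\infty$, the variable $X_v$ almost surely takes values in a fixed countable set. With $h$ denoting binary entropy,
$$H(X_o)\le\log|\mathcal M_0|+\sum_{j\ge1}\big(h(\lambda_j)+\lambda_j(1+N_j\ell_j)\log Q_j\big)<\infty. \tag{8}$$

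The process $X$ determines $m^j_v$ whenever $v\in S_j$. By (6), it almost surely has the following consistency property.

> **(C)** If $v\in S_{j-1}$ and $(x,k,t,y)\in m_v^{j-1}$, then some $w\in S_j\cap B(v,r_j)$ satisfies $x^j_w=x$ and $s^j_{w,k}(t)=y$.

In tower A, the process $X$ is blind to a global rotation of the phases.

**Lemma 3 (hidden symmetry).** *In tower A, for each $j\ge1$ there is a measure-preserving transformation of the seeds that fixes $\mathcal E$ and $X$ almost surely and replaces every $\alpha^j_w$ by $\alpha^j_w+1$.*

*Proof.* At every vertex $w$, simultaneously make the replacements
$$\alpha^j_w\mapsto\alpha^j_w+1,\qquad\beta^j_w\mapsto\beta^j_w-1,$$
$$\pi^j_{w,k}\mapsto\pi^j_{w,k}+\big(\mathbf 1\{k=\alpha^j_w\}-\mathbf 1\{k=\alpha^j_w+1\}\big)\iota_j(m^j_w).$$
Leave all other seeds unchanged.

By Lemma 2, $m^j$ depends only on higher layers. Given those layers and the phases, each pad is translated by a fixed vector with sum zero. Hence the transformation preserves the law of the seeds.

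It fixes the messages of all levels at least $j$, the shares (5), and the sums $\alpha^j_w+\beta^j_v$. By (6), it fixes all lower messages as well. It therefore fixes $X$. ∎

## 4. Rigidity

Both theorems rest on the following proposition.

**Proposition 4.** *Let $X'$ have the same law as $X$, and let it be coupled invariantly with the seeds and messages of tower A or tower B. For tower A, assume in addition that*
$$X'=\Phi(X,U), \tag{9}$$
*where $\Phi$ is equivariant and $U$ is an IID process independent of the seeds. If $(X,X')$ is hypercontractive, then*
$$\mathbb P(Y_o\ne Y'_o)>0.98.$$

Primes always denote data read from $X'$. Since $X'$ has the law of $X$, it satisfies (C).

For $j\ge1$, a *twin* of $w\in S_j$ is a vertex $w'\in S'_j\cap B(w,R_j)$ whose level-$j$ name in $X'$ equals $x^j_w$. Call $w$ *intact at level $j$* if it has a twin whose level-$j$ shares in $X'$ all equal those of $w$. Call $v\in S_0$ *intact at level $0$* if $Y_v=Y'_v$. Put
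$$\delta_j=\mathbb P(o\text{ is not intact at level }j\mid o\in S_j).$$
Thus $\delta_0=\mathbb P(Y_o\ne Y'_o)$.

**Lemma 5.** *If $(X,X')$ is hypercontractive, then $\delta_j\to1$.*

*Proof.* Sum over the name of $o$ and the position of its twin, and apply (3). This gives
$$(1-\delta_j)\lambda_j\le Q_j\,b_j\,(\lambda_j/Q_j)^{2/(1+\theta)}.$$
With $\gamma=(1-\theta)/(1+\theta)>0$, we obtain $1-\delta_j\le b_jQ_j^{-\gamma}$. This tends to zero by (4). ∎

**Lemma 6.** *For a coupling as in Proposition 4, hypercontractive or not,*
$$\delta_j\le\delta_{j-1}+12/N_j\qquad\text{for all }j\ge1.$$

Since $\sum_{j\ge1}12/N_j<0.02$, Lemmas 5 and 6 imply Proposition 4.

*Proof of Lemma 6.* Fix $j$. We drop the index $j$ from $N,D,M,\ell,Q,\kappa,p$, and from the seeds and shares of layer $j$. Put $\varepsilon=1/N$.

Let $H$ be the bipartite graph on disjoint copies of $S_{j-1}$ (the *children*) and $S_j$ (the *parents*), in which each child is joined to its $j$-parents. Intactness refers to level $j-1$ for children and to level $j$ for parents.

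The *intensity* of an invariant random set of edges of $H$ is the expected number of its edges whose child is $o$. By mass transport, this is also the expected number whose parent is $o$. The intensity of all of $H$ is
$$\mu:=D\lambda_{j-1}=M\lambda_j.$$

**Step 1: most of $H$ is a nearly biregular forest.**

Call a child *good* if its degree is within $\varepsilon D$ of $D$. Call a parent *good* if its degree is within $\varepsilon M$ of $M$, its children have distinct evaluation points, and it lies on no cycle of $H$. Goodness depends only on $\mathcal E$.

Given $v\in S_{j-1}$, the degree of the child $v$ is a sum of independent Bernoulli variables with total mean $D$. By Chebyshev's inequality, $v$ fails to be good with probability at most $1/(\varepsilon^2D)\le\varepsilon$.

Given $w\in S_j$, the degree condition for the parent $w$ likewise fails with probability at most $1/(\varepsilon^2M)=N^{-94}$. The expected number of pairs of its children with the same evaluation point is at most $M^2/Q\le N^{-108}$. For $n\ge2$, the expected number of cycles of length $2n$ through $w$ is at most
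$$\lambda_{j-1}^{n}\lambda_j^{n-1}\kappa^{2n}\,(p^{2n})(w,w)\le\lambda_j^{-1}(DM)^n\|p\|^{2n}\le N^{100-298n}.$$
Summing these bounds shows that $w$ fails to be good with probability at most $\varepsilon$.

Let $\mathcal F$ be the set of edges with both endpoints good. Edges with a good child have intensity at least $(1-\varepsilon)^2\mu$, and so do edges with a good parent. Hence
$$H\setminus\mathcal F\text{ has intensity at most }4\varepsilon\mu. \tag{10}$$

The graph $\mathcal F$ is a forest with all degrees at most $2M$. Put $A(v,w)=1$ if the child $v$ and the parent $w$ are adjacent in $\mathcal F$, and $A(v,w)=0$ otherwise. Then
$$\|A\|\le\sqrt{8M}. \tag{11}$$
To see this, choose a root in each tree. Let $(Tf)(u)$ be the value of $f$ at the neighbor of $u$ toward the root, and let it be zero at roots. Then $\|T\|\le\sqrt{2M}$. The adjacency operator of $\mathcal F$ is $T+T^*$, and $A$ is one of its blocks.

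**Step 2: intact children rarely read changed shares.**

Call a parent *ambiguous* if it has more than one twin. If $o$ is ambiguous, two vertices of $S'_j\cap B(o,R_j)$ have the same name. By (4), this has probability at most
$$b_j^2/Q\le N^{-300}\le\varepsilon\lambda_j. \tag{12}$$

For $w\in V$ and $k\in\mathbb Z/N$, put $e_{w,k}=1$ if $w\in S_j$ and either

- $w$ has no twin, or
- $w$ has exactly one twin $w'$, and $s'_{w',k}\ne s_{w,k}$.

Otherwise put $e_{w,k}=0$. Call $w$ *damaged* if $e_{w,k}=1$ for some $k$. A parent that is neither intact nor ambiguous is damaged.

Call an edge $vw\in\mathcal F$ *accidental* if its child $v$ is intact and reads some $(w,k)$ with $e_{w,k}=1$.

Consider such an edge and such a $k$. Since $v$ is intact, some $v'\in S'_{j-1}\cap B(v,R_{j-1})$ has the message $m^{j-1}_v$ in $X'$. This message contains $(x_w,k,t_v,s_{w,k}(t_v))$. Property (C) for $X'$ provides $w'\in S'_j\cap B(v',r_j)$ with name $x_w$ and
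$$s'_{w',k}(t_v)=s_{w,k}(t_v).$$
The distance from $w$ to $w'$ is at most $r_j+R_{j-1}+r_j=R_j$, so $w'$ is a twin of $w$. Since $e_{w,k}=1$, it is the only twin, and $t_v$ is a root of the nonzero polynomial $s_{w,k}-s'_{w',k}$.

For each $k$, this polynomial has fewer than $\ell$ roots. The children of the good parent $w$ have distinct evaluation points. Thus each parent meets at most $N\ell$ accidental edges, and
$$\text{the accidental edges have intensity at most }N\ell\lambda_j=N^{-24}\mu. \tag{13}$$

**Step 3: intact children rarely have damaged parents.**

Call an edge of $\mathcal F$ a *leak* if its child is intact and its parent is damaged. We claim that
$$\text{the leaks have intensity at most }4\varepsilon\mu. \tag{14}$$
A good child has at most $2D$ parents, so the degree restriction in the definition of reading holds for every edge of $\mathcal F$.

*Tower B.* Let $w$ be a good damaged parent, and choose $k$ with $e_{w,k}=1$. A leak $vw$ is accidental unless $v$ does not read $(w,k)$, in which case $\beta_v=k-\alpha_w$. Hence the number of non-accidental leaks at $w$ is at most $\max_zn_w(z)$, where $n_w(z)$ counts the children $v$ of $w$ with $\beta_v=z$.

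Given $\mathcal E$, each $n_w(z)$ is binomial with parameters $n=\deg w\le2M$ and $1/N$. Therefore
$$\mathbb E\big[\max_zn_w(z)\mid\mathcal E\big]\le\frac nN+\Big(\sum_z\operatorname{Var}(n_w(z)\mid\mathcal E)\Big)^{1/2}\le\frac{2M}N+\sqrt{2M}\le3\varepsilon M.$$
Together with (13), this proves (14) for tower B.

*Tower A.* For $z\in\mathbb Z/N$ define
$$\bar e_w=\frac1N\sum_ke_{w,k},\qquad g^z_w=\bar e_w-e_{w,\alpha_w+z}.$$
By (9), each $e_{w,k}$ is a function of $(X,U)$. Apply the transformation of Lemma 3, leaving $U$ unchanged. It fixes $\mathcal E$ and every $e_{w,k}$, and increases $\alpha_w$ by one. Consequently, $\mathbb E[e_{w,\alpha_w+z}\mid\mathcal E]$ does not depend on $z$. Averaging over $z$ gives
$$\mathbb E[g^z_w\mid\mathcal E]=0.$$

The process $g^z$ is an equivariant function of $\mathcal E$ and of the independent IID process formed by the phases, the pads and $U$. Also $|g^z_w|\le\mathbf 1\{w\in S_j\}$. Lemma 1 and (11) yield
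$$\mathbb E(Ag^z)_o^2\le8M\lambda_j=8\mu.$$
Since $(Ag^z)_o=0$ unless $o\in S_{j-1}$, the Cauchy–Schwarz inequality gives
$$\mathbb E|(Ag^z)_o|\le\sqrt{8\mu\lambda_{j-1}}=\mu\sqrt{8/D}=\sqrt8\,N^{-3}\mu. \tag{15}$$

Let $v$ be an intact child. The number of accidental edges at $v$ is
$$\operatorname{acc}(v)=\sum_wA(v,w)\,e_{w,\alpha_w+\beta_v}.$$
Every damaged parent has $N\bar e_w\ge1$. The number of leaks at $v$ is therefore at most
$$N\sum_wA(v,w)\bar e_w=N\big(\operatorname{acc}(v)+(Ag^{\beta_v})_v\big)\le N\Big(\operatorname{acc}(v)+\sum_z|(Ag^z)_v|\Big).$$
By (13) and (15), the leaks have intensity at most $(N^{-23}+\sqrt8\,N^{-1})\mu\le4\varepsilon\mu$. This proves (14) for tower A.

**Step 4: counting edges.**

By Step 1 and (12), the probability that $o$ is a good damaged parent is at least $(\delta_j-2\varepsilon)\lambda_j$. Such a parent has degree at least $(1-\varepsilon)M$. The edges with a good damaged parent therefore have intensity at least $(\delta_j-3\varepsilon)\mu$.

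Each of these edges lies outside $\mathcal F$, or is a leak, or has a good child that is not intact. Edges of the last kind have intensity at most
$$(1+\varepsilon)D\,\delta_{j-1}\lambda_{j-1}\le(\delta_{j-1}+\varepsilon)\mu.$$
Using (10) and (14), we obtain
$$\delta_j-3\varepsilon\le4\varepsilon+4\varepsilon+\delta_{j-1}+\varepsilon.$$
This proves Lemma 6, and with it Proposition 4. ∎

## 5. Proof of Theorem A

Let $X$ be the visible process of tower A. By Lemma 2, it is a factor of IID.

### 5.1 No product with $X$ is isomorphic to an IID process

Suppose that $\Theta$ is an isomorphism from $X\times W$ to an IID process with one-site law $\nu$. Then $W$ is a factor of IID. Realize it as an equivariant function of an IID process $U^1$ independent of the seeds. The process $\omega=\Theta(X,W)$ has law $\nu^V$.

Choose a measurable map $\phi$ that sends the standard Gaussian measure on $\mathbb R$ to $\nu$. Fix $\theta\in(0,1)$. Using a further independent IID process $U^2$, perform the following independently at each vertex $v$.

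1. Sample $\zeta_v$ from the regular conditional distribution of a standard Gaussian given that its image under $\phi$ is $\omega_v$.
2. Put $\zeta'_v=\theta\zeta_v+\sqrt{1-\theta^2}\,\eta_v$, where $\eta_v$ is a fresh standard Gaussian.
3. Put $\omega'_v=\phi(\zeta'_v)$.

Let $X'$ be the first component of $\Theta^{-1}(\omega')$. It has the law of $X$ and satisfies (9) with $U=(U^1,U^2)$.

The pair $(\zeta,\zeta')$ has the law described in Section 2. There is a single measurable map $\Psi$, not depending on $\theta$, with $X=\Psi(\zeta)$ and $X'=\Psi(\zeta')$. By (1), the coupling $(X,X')$ is hypercontractive. By (2), $\mathbb P(Y_o\ne Y'_o)<1/2$ when $\theta$ is close enough to $1$. This contradicts Proposition 4.

### 5.2 A finite alphabet

Let $\tau$ be a process of IID fair bits, independent of $X$. We finish with a standard greedy recoding.

**Lemma 7.** *The process $(X,\tau)$ is isomorphic to a finite-valued process $\widetilde X$.*

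*Proof.* By (8), there is a prefix-free binary code $\operatorname{code}(\cdot)$ for the alphabet of $X$ with finite expected length. Choose an integer $K>\mathbb E|\operatorname{code}(X_o)|$. Give every vertex $K$ ordered empty cells.

Obtain IID uniform labels as a factor of $\tau$, as in Section 2. Given an integer $r\ge0$ and rational intervals $I,J$, define a partial injection of $V$ as follows. Send $v$ to $w$ if $v$ is the unique vertex of $B(w,r)$ with label in $I$, and $w$ is the unique vertex of $B(v,r)$ with label in $J$.

List these partial injections as $\psi_1,\psi_2,\dots$, repeating each triple $(r,I,J)$ infinitely often. They depend equivariantly on $\tau$. Almost surely the labels are distinct, so any $v,w$ in the same component satisfy $\psi_n(v)=w$ for infinitely many $n$.

At step $n$, each vertex $v$ that has not finished writing $\operatorname{code}(X_v)$ writes its next bit in the first empty cell at $\psi_n(v)$. It does nothing if $\psi_n(v)$ is undefined or has no empty cell. Let $\widetilde X_v$ consist of $\tau_v$ and the final contents of the cells at $v$.

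If some vertex never finishes, then every cell in its component is eventually full. Let $f_v$ be the indicator that every cell in the component of $v$ is eventually full. The process $f$ is a factor of IID and satisfies $Pf=f$. Apply Lemma 1 to $f-\mathbb Ef_o$, with trivial environment and $A=P$. Since $\|P\|<1$, the process $f$ is almost surely constant. If $f=1$, mass transport gives $K\le\mathbb E|\operatorname{code}(X_o)|$, a contradiction. Hence every vertex finishes.

From $\widetilde X$ we can recover the maps $\psi_n$ and replay the procedure. Inductively, after each step we know the bits written by each vertex and the number of occupied cells at each vertex. Since the code is prefix-free, we also know which vertices have finished. Thus $\widetilde X$ determines $X$ equivariantly. ∎

The process $\widetilde X$ is a finite-valued factor of IID. For every action $W$,
$$\widetilde X\times W\cong X\times(\tau\times W),$$
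which is not isomorphic to an IID process by Section 5.1. Taking $W$ trivial gives the same conclusion for $\widetilde X$ itself.

In case (I), $\widetilde X$ is essentially free because it factors onto $\tau$. It is a factor of every nontrivial Bernoulli shift by [8]. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Let $X$ be the visible process of tower B, and let $Y=m^0$. The process $Y$ is invariant and finite-valued.

### 6.1 The tail of $Y$ is trivial

Let $T$ be a tail event of $Y$, and fix $j\ge1$. By (6), $Y$ is a function of bounded range of $m^j$ and the seeds of layers $1,\dots,j$. Changing finitely many of these seeds changes only finitely many coordinates of $Y$, so it does not affect $T$. By (7) and Kolmogorov's zero–one law, $\mathbb P(T\mid m^j)\in\{0,1\}$ almost surely. Thus
$$T\in\sigma(m^j)\quad\text{modulo null sets, for every }j\ge1. \tag{16}$$

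Now fix a finite set $F\subset V$ and an event $E$ determined by $(Y_v)_{v\in F}$. Put $F_0=F$. Let $F_i$ be the set of vertices having a share that is read in layer $i$ by a member of $F_{i-1}$. Then
$$|F_{j-1}|\le|F|\prod_{i=1}^{j-1}2D_i\le|F|\,N_j.$$
The set $F_{j-1}$ is determined by the seeds of the layers below $j$. Those seeds and $(m^{j-1}_v)_{v\in F_{j-1}}$ determine whether $E$ occurs.

Let $\mathcal D_j$ be the event that no two distinct vertices of $F_{j-1}$ have a common $j$-parent. Two given distinct vertices $u,v$ have a common $j$-parent with probability at most
$$\lambda_j\kappa_j^2\sum_wp_j(u,w)p_j(v,w)\le D_j\kappa_j\|p_j\|^2\le N_j^{-288}.$$
Since $F_{j-1}$ is independent of layer $j$,
$$\mathbb P(\mathcal D_j^c)\le|F|^2N_j^{-286}.$$

Condition on $m^j$ and on all seeds of layers $1,\dots,j$ except the pads of layer $j$. These seeds determine $\mathcal D_j$. On $\mathcal D_j$, the members of $F_{j-1}$ together read at most $N_j-1$ shares of any one vertex.

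Any $N_j-1$ coordinates of a pad are independent and uniform. By (5), the shares that are read are therefore independent and uniform, whatever the value of $m^j$. Integrating over the other seeds and using (7), we see that $\mathbb P(E\cap\mathcal D_j\mid m^j)$ is constant. The event $\mathcal D_j$ is also independent of $m^j$. Hence
$$|\mathbb P(E\mid m^j)-\mathbb P(E)|\le|F|^2N_j^{-286}.$$

By (16), the same bound holds for $|\mathbb P(E\cap T)-\mathbb P(E)\mathbb P(T)|$. Letting $j\to\infty$ shows that $T$ is independent of every cylinder event of $Y$. It is therefore independent of itself, and $\mathbb P(T)\in\{0,1\}$.

### 6.2 The process $Y$ is far from every factor of IID

Suppose that $Y$ has an invariant coupling with a factor of IID $\widehat Y$ such that $\mathbb P(Y_o\ne\widehat Y_o)\le1/3$. Write $\widehat Y=\Psi(\zeta)$, where $\zeta$ is IID standard Gaussian and $\Psi$ is equivariant.

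Let $\mathcal T$ denote the whole of tower B, with its seeds and messages. Taking relatively independent joinings over $Y$ and over $\widehat Y$ gives an invariant coupling $(\mathcal T,\zeta)$ with
$$\mathbb P\big(Y_o\ne\Psi(\zeta)_o\big)\le1/3.$$
Let $\Lambda_\zeta$ be the conditional law of $\mathcal T$ given $\zeta$.

Take a Gaussian pair $(\zeta,\zeta')$ with correlation $\theta$. Given this pair, sample towers $\mathcal T$ and $\mathcal T'$ independently from $\Lambda_\zeta$ and $\Lambda_{\zeta'}$. This is an invariant coupling of two copies of tower B.

Apply (1) to $f(\zeta)=\Lambda_\zeta(X\in E)$ and $g(\zeta')=\Lambda_{\zeta'}(X\in E')$. It shows that the coupling $(X,X')$ of the visible processes is hypercontractive. On the other hand, (2) gives
$$\mathbb P(Y_o\ne Y'_o)\le\tfrac23+\mathbb P\big(\Psi(\zeta)_o\ne\Psi(\zeta')_o\big)<0.98$$
when $\theta$ is close enough to $1$. This contradicts Proposition 4 and completes the proof of Theorem B. ∎

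## References

1. N. Alon, J. Bruck, J. Naor, M. Naor and R. Roth, *Construction of asymptotically good low-rate error-correcting codes through pseudo-random graphs*, IEEE Trans. Inform. Theory 38 (1992).
2. T. Austin, *The geometry of model spaces for probability-preserving actions of sofic groups*, Anal. Geom. Metr. Spaces 4 (2016).
3. Á. Backhausz, B. Gerencsér, V. Harangi and M. Vizer, *Correlation bound for distant parts of factor of IID processes*, arXiv:1603.08423.
4. Á. Backhausz, B. Szegedy and B. Virág, *Ramanujan graphings and correlation decay in local algorithms*, Random Structures Algorithms 47 (2015).
5. K. Ball, *Factors of independent and identically distributed processes with non-amenable group actions*, Ergodic Theory Dynam. Systems 25 (2005).
6. I. Benjamini and O. Schramm, *Percolation beyond $\mathbb Z^d$, many questions and a few answers*, Electron. Commun. Probab. 1 (1996).
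7. L. Bowen, *The ergodic theory of free group actions: entropy and the $f$-invariant*, Groups Geom. Dyn. 4 (2010).
8. L. Bowen, *Finitary random interlacements and the Gaboriau–Lyons problem*, Geom. Funct. Anal. 29 (2019).
9. L. Bowen, *Examples in the entropy theory of countable group actions*, Ergodic Theory Dynam. Systems 40 (2020); arXiv:1704.06349.
10. G. Brassard, D. Chaum and C. Crépeau, *Minimum disclosure proofs of knowledge*, J. Comput. System Sci. 37 (1988).
11. S. Kalikow, *$T,T^{-1}$ transformation is not loosely Bernoulli*, Ann. of Math. 115 (1982).
12. A. S. Kechris and T. Tsankov, *Amenable actions and almost invariant sets*, Proc. Amer. Math. Soc. 136 (2008).
13. H. Kesten, *Full Banach mean values on countable groups*, Math. Scand. 7 (1959).
14. R. Lyons, *Factors of IID on trees*, Combin. Probab. Comput. 26 (2017); arXiv:1401.4197.
15. R. Lyons and F. Nazarov, *Perfect matchings as IID factors on non-amenable groups*, European J. Combin. 32 (2011).
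16. E. Nelson, *The free Markoff field*, J. Funct. Anal. 12 (1973).
17. D. Ornstein, *Factors of Bernoulli shifts are Bernoulli shifts*, Adv. Math. 5 (1970).
18. D. Ornstein, *An example of a Kolmogorov automorphism that is not a Bernoulli shift*, Adv. Math. 10 (1973).
19. D. Ornstein and B. Weiss, *Entropy and isomorphism theorems for actions of amenable groups*, J. Analyse Math. 48 (1987).
20. S. Popa, *Some computations of 1-cohomology groups and construction of non-orbit-equivalent actions*, J. Inst. Math. Jussieu 5 (2006).
21. S. Popa, *On the superrigidity of malleable actions with spectral gap*, J. Amer. Math. Soc. 21 (2008).
22. S. Popa and R. Sasyk, *On the cohomology of Bernoulli actions*, Ergodic Theory Dynam. Systems 27 (2007).
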